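\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title{Global large solutions and incompressible limit for a two-dimensional viscous gas with large entropy variations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Navier--Stokes equations for an ideal gas without heat conduction, in the plane and on the two-dimensional torus. For arbitrarily large ill-prepared data, and for any initial density bounded from above and from below, we prove that a unique global strong solution exists as soon as the Mach number is small. We then derive the inhomogeneous incompressible Navier--Stokes system for all times, in the plane when the initial density is constant outside a compact set, and in both geometries for well-prepared data. In the other cases the acoustic waves leave at most a force of the form $\rho\nabla k$.
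The difficulty is that the entropy is not dissipated, so that the Shizuta--Kawashima (SK) condition fails, and that it is neither small nor continuous. Following an idea of Burtea, Crin-Barat and Tan, we separate the entropy from a dissipative subsystem in which it acts only as a weight. A second weight, which is a power of the pressure, cancels the resonant acoustic interaction. The resulting estimate is uniform in time and in the Mach number.
\end{abstract}

\section{Introduction}

\subsection{Motivations}

A gas that moves slowly compared with the speed of sound is usually described by incompressible equations. If its entropy is not uniform, as for a hot plume in cold air, the density keeps variations of order one. The formal limit is then the inhomogeneous incompressible Navier--Stokes system, see \cite[Chapter 1]{Lions}. In dimension two this system is globally well posed for large data, even if the density is only bounded from above and from below \cite{PZZ,HSWZ}. This raises two questions.
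\begin{enumerate}
\item Does the compressible flow exist for all time, for data of any size, when the Mach number is small?
\item Does it converge for all time to an incompressible flow?
\end{enumerate}
For a barotropic gas, Danchin answered both questions positively \cite{Dan1,Dan2}. When the entropy varies at order one, the acoustic operator has variable coefficients which are themselves unknowns. The theory of M\'etivier and Schochet \cite{MS1} and of Alazard \cite{Alazard} deals with this on a short time interval and for smooth densities. To our knowledge, both questions have remained open beyond that interval.

We answer the first question for an ideal gas without heat conduction, in the plane and on the torus. We answer the second one in the plane for localized density variations, and in both geometries for well-prepared data. No regularity of the density is needed.

\subsection{Presentation of the models and main results}

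Let $\Omega=\R^2$ or $\Omega=\T^2=\R^2/\mathbb{Z}^2$. The density $\rho$, the velocity $u$ and the pressure $P$ of the gas satisfy
\begin{equation}\label{NS}\tag{$NS_\eps$}
\left\{
\begin{aligned}
&\partial_t\rho+\dv(\rho u)=0,\\
&\rho(\partial_tu+u\cdot\nabla u)+\eps^{-2}\nabla P=\cA u,\\
&\partial_tP+u\cdot\nabla P+\gamma P\dv u=(\gamma-1)\eps^2\Phi(u).
\end{aligned}
\right.
\end{equation}
The parameter $\eps\in(0,1]$ is the Mach number, the temperature is proportional to $P/\rho$, and
\[
S(u)=\mu(\nabla u+\nabla u^T)+\lambda\dv u\,I,\qquad \cA u=\dv S(u),\qquad \Phi(u)=S(u):\nabla u .
\]
We assume that
\[
\gamma>1,\qquad \mu>0,\qquad \mu+\lambda\geq0,
\]
and we set $\nu=2\mu+\lambda$. Then $\Phi(u)\geq0$ and $\int\Phi(u)\geq\mu\|\nabla u\|_{L^2}^2$. We write $P=1+\eps p$ and prescribe
\begin{equation}\label{data}
(\rho,p,u)|_{t=0}=(\rho_0,p_0,u_0),\qquad \rho_*\leq\rho_0\leq\rho^*,\qquad p_0\in H^1\cap W^{1,4},\qquad u_0\in H^2,
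\end{equation}
where $0<\rho_*\leq\rho^*$ are arbitrary and $\rho_0$ is merely measurable. The data are \emph{ill prepared}: neither $\nabla p_0$ nor $\dv u_0$ has to be small.

We say that a solution is \emph{strong} if, on every bounded time interval, $\rho^{\pm1}$ and $P^{\pm1}$ are bounded and
\[
p\in L^\infty(H^1\cap W^{1,4}),\qquad u\in L^\infty(H^2),\qquad \partial_tu\in L^\infty(L^2),\qquad \nabla u\in L^2(L^\infty).
\]
The mass equation is understood in the sense of distributions. We denote by $\dot f=\partial_tf+u\cdot\nabla f$ the material derivative. Unless stated otherwise, constants depend only on $\gamma,\mu,\lambda,\rho_*,\rho^*$.

\begin{theorem}\label{Th1}
There are constants $C_0,C_1$ with the following property. For data satisfying \eqref{data}, set $E=1+\|(p_0,u_0)\|_{L^2}^2$ and
\[
D=\|\nabla p_0\|_{L^2}+\|\dv u_0\|_{L^2}+\eps^{1/2}\|\nabla p_0\|_{L^4}+\eps\|\nabla u_0\|_{L^2}^2+\eps\|\nabla^2u_0\|_{L^2}.
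\]
If
\begin{equation}\label{small}
\eps(1+D)\,e^{C_0E}\leq1,
\end{equation}
then \eqref{NS} has a unique global strong solution. It satisfies $\rho_*/2\leq\rho\leq2\rho^*$ and, with all norms taken on $\R_+\times\Omega$,
\begin{gather}
\|(p,u)\|_{L^\infty(L^2)}^2+\|\nabla u\|_{L^2(L^2)}^2\leq C_1E,\label{est1}\\
\|(\nabla p,\dv u)\|_{L^\infty(L^2)}+\eps\|\nabla u\|^2_{L^\infty(L^2)}+\eps\|\dot u\|_{L^\infty(L^2)}+\eps\|\nabla\dot u\|_{L^2(L^2)}\leq e^{C_1E}D,\label{est2}\\
\|\eps p\|_{L^\infty(L^\infty)}+\|\eps\nabla u\|_{L^2(L^\infty)}\leq e^{C_1E}\big(\eps(1+D)\big)^{1/3}.\label{est3}
\end{gather}
If $(\rho_0-\bar\rho,p_0,u_0)\in H^4$ for some constant $\bar\rho>0$, then $(\rho-\bar\rho,p,u)\in\mathcal{C}(\R_+;H^4)$ and the solution is classical.
\end{theorem}

\begin{remark}
For any fixed data, \eqref{small} holds for all small $\eps$. The threshold depends on $\rho_0$ only through $\rho_*$ and $\rho^*$. An equivalent statement at Mach number one, with arbitrarily large energy, is Theorem \ref{Th3} below.
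\end{remark}

The limit $\eps\to0$ is described by
\begin{equation}\label{INS}\tag{$INS$}
\left\{
\begin{aligned}
&\partial_t\rho+\dv(\rho v)=0,\qquad \dv v=0,\\
&\partial_t(\rho v)+\dv(\rho v\otimes v)-\mu\Delta v+\nabla\Pi=\rho\nabla k .
\end{aligned}
\right.
\end{equation}
For $k=0$ this is the inhomogeneous incompressible Navier--Stokes system. Its momentum equation, together with the initial condition, is tested against divergence-free fields in $\mathcal{C}_c^\infty([0,\infty)\times\Omega)$.

\begin{theorem}\label{Th2}
Fix a measurable $\rho_0$ with $\rho_*\leq\rho_0\leq\rho^*$. Let $(p_0^\eps,u_0^\eps)$ be bounded in $H^2$, with $u_0^\eps\rightharpoonup u_0$, and let $(\rho^\eps,p^\eps,u^\eps)$ be the solutions of Theorem \ref{Th1}. Along a subsequence $\eps\to0$ and for every $T>0$,
\[
\rho^\eps\to\rho\ \text{ in }\mathcal{C}([0,T];L^2_\loc),\qquad u^\eps\rightharpoonup v\ \text{ in }L^2(0,T;H^1),\qquad \tfrac12|u^\eps-v|^2\rightharpoonup k\ \text{ in }L^2((0,T)\times\Omega).
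\]
Moreover $\nabla k\in L^{4/3}((0,T)\times\Omega)$, and $(\rho,v,k)$ solves \eqref{INS} with initial density $\rho_0$ and initial momentum $\rho_0u_0$.

One has $k=0$, so that $u^\eps\to v$ strongly in $L^2_\loc([0,\infty)\times\Omega)$, in each of the following cases:
\begin{enumerate}
\item[(i)] $\|\nabla p_0^\eps\|_{L^2}+\|\dv u_0^\eps\|_{L^2}\to0$;
\item[(ii)] $\Omega=\R^2$ and $\rho_0$ is constant outside a compact set.
\end{enumerate}
\end{theorem}

\begin{remark}
On the torus with ill-prepared data, the formal computations of \cite{BDGL} indicate that an additional force is really present. We identify its form, but we do not determine $k$. We also do not treat vacuum, heat conduction or dimension three.
\end{remark}

\subsection{A short review of results concerning the low Mach number limit}

The limit of smooth flows on a short time interval goes back to Klainerman and Majda \cite{KM}. For barotropic viscous flows in dimension two, global large solutions were obtained by Hagstrom and Lorenz \cite{HL} for well-prepared data and by Danchin \cite{Dan1,Dan2} for ill-prepared data; see also \cite{Fujii}. Weak solutions are treated in \cite{LM}, and in \cite{FN} for heat-conducting fluids whose temperature varies at order $\eps$. In these works the density tends to a constant.

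For entropy variations of order one, M\'etivier and Schochet \cite{MS1} proved uniform local existence for the Euler equations, and convergence in the whole space. Alazard \cite{Alazard} extended this to the Navier--Stokes equations, with or without heat conduction. Jiang and Ou \cite{JO} considered well-prepared data in bounded domains, without heat conduction. All these results are local in time and require a smooth density. In the periodic case the acoustic eigenvalues move and may cross, which is an obstacle to averaging \cite{MS2,BDGL}. Our proof of Theorem \ref{Th1} uses neither averaging nor dispersion.

Danchin and Mucha \cite{DM1,DM3} reached the inhomogeneous incompressible system, for large two-dimensional data, from the barotropic equations. They do so by letting the bulk viscosity tend to infinity, which removes the acoustic waves. Here the viscosities are fixed.

At a fixed Mach number, System \eqref{NS} violates the (SK) condition of \cite{SK}, since $(\rho(x),P=1,u=0)$ is a steady state for any function $\rho$. Global solutions are known near constant states \cite{LZ,DuanMa} and for large one-dimensional data \cite{Li}. Recent works on discontinuous densities include \cite{FM}, on local well-posedness with heat conduction, and \cite{PV}, on uniqueness for barotropic flows.

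\subsection{Strategy of proof}

Our starting point is the work of Burtea, Crin-Barat and Tan \cite{BCT} on a two-phase model which violates the (SK) condition; see also \cite{BCG}. They change unknowns so that the undamped mode is transported and the other unknowns solve a dissipative subsystem. They estimate this subsystem, uniformly in the singular parameter, with a functional weighted by its coefficients. Their nonlinear unknowns are chosen to cancel the one coupling that cannot be estimated.

We follow the same plan. The undamped mode is $y=\rho P^{-1/\gamma}$, and the subsystem for $(P,u)$ sees $y$ only through the factor $\rho$ in front of the acceleration. In contrast with \cite{BCT}, however, $y$ is large and discontinuous, and the energy is large.

Since $\rho$ cannot be differentiated in space, we differentiate along the flow, as in Hoff's theory \cite{Hoff}. The acceleration $a=\dot u$ and the expansion rate $\theta=\dv u$ solve a viscous wave system. Its natural energy produces two cubic terms,
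\[
\int\theta^3\qquad\text{and}\qquad\int\theta\det\nabla u,
\]
which the dissipation $\|\nabla a\|_{L^2}^2$ does not control. The first one is the resonant self-interaction of sound waves. We show that it disappears exactly if the energy is weighted by $P^{-1-1/\gamma}$. The second one is a time derivative up to admissible terms, and we include it in the functional. This use of the Jacobian structure is borrowed from the incompressible theory \cite{Des,DM2}. Each remaining term is either of higher order or contains the factor $\|\nabla u\|_{L^2(L^2)}$. By the energy identity, this factor is small on each of finitely many time intervals covering $\R_+$, and this closes the estimate.

To pass to the limit we adapt the local method of Lions and Masmoudi \cite{LM}, which gives the force $\rho\nabla k$. In the plane we then use the idea of \cite{MS1} that acoustic waves escape if the frozen wave operator has no eigenvalue. We implement it through Wiener's theorem, in the spirit of \cite{Fei}. This requires the limit density to stay constant near infinity, which is not known beforehand. We deduce it from the form of the force, by proving that $v\in L^1(0,T;L^\infty)$.

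\medskip
Section \ref{S2} collects the classical results that we use. In Section \ref{S3} we change unknowns and state Theorem \ref{Th3}, which implies Theorem \ref{Th1}. The main estimate is established in Section \ref{S4} and Theorem \ref{Th3} is proved in Section \ref{S5}. Section \ref{S6} contains the proof of Theorem \ref{Th2}. A linear Stokes problem is treated in the Appendix.

\section{A primer on functional inequalities and classical results}\label{S2}

For $1\leq L<\infty$ let $\Omega_L=\R^2/(L\mathbb{Z})^2$, and let $\Omega_\infty=\R^2$. We write $\|\cdot\|_r$ for the norm of $L^r$, and $\|\cdot\|_{s,r}$ for the norm of $L^s(I;L^r)$, where $I$ is the time interval under consideration.

\begin{proposition}\label{Ineq}
The following inequalities hold on $\Omega_L$, with $C$ independent of $L$. If $L=\infty$, or if $f$ has zero mean,
\begin{equation}\label{GN}
\|f\|_4^2\leq C\|f\|_2\|\nabla f\|_2,\qquad \|f\|_3^3\leq C\|f\|_2^2\|\nabla f\|_2,\qquad \|f\|_\infty\leq C\|f\|_2^{1/3}\|\nabla f\|_4^{2/3}.
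\end{equation}
The first one also holds if $\int\rho f=0$ with $\rho_*/2\leq\rho\leq2\rho^*$. For a scalar $f\in H^1$ and a vector field $g\in H^2$,
\begin{equation}\label{Wente}
\Big|\int f\det\nabla g\Big|\leq C\|\nabla f\|_2\|\nabla g\|_2^2 .
\end{equation}
\end{proposition}

These are the Gagliardo--Nirenberg inequalities and Wente's inequality \cite{Wente,CLMS}. They are invariant under dilations. The periodic version of \eqref{Wente} follows from the planar one by subtracting the means, cutting off and using Poincar\'e's inequality. If $\int\rho f=0$, the mean $\bar f$ satisfies $\bar f\int\rho=\int\rho(\bar f-f)$, so that $\|f\|_4\leq C\|f-\bar f\|_4$.

Next, we recall the local theory for symmetric hyperbolic--parabolic systems \cite[Chapter II]{Kaw}. Its proof is the same in the periodic case.

\begin{proposition}\label{Local}
Let $(\rho_0-\bar\rho,P_0-1,u_0)\in H^4(\Omega_L)$, with $\bar\rho>0$, $\inf\rho_0>0$ and $\inf P_0>0$. Then $(NS_1)$ has a unique solution with $(\rho-\bar\rho,P-1,u)\in\mathcal{C}([0,T];H^4)$ and $u\in L^2(0,T;H^5)$. The time $T>0$ is bounded from below in terms of the norm of the data and of the two infima.
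\end{proposition}

We call these solutions \emph{smooth}. Three further results will be used in Section \ref{S6}.

\begin{proposition}\label{Tools}
\begin{enumerate}
\item[(a)] {\rm(\cite{DL})} Let $v\in L^2(0,T;H^1)$ be divergence free and let $\rho_0\in L^\infty$. The equation $\partial_t\rho+\dv(\rho v)=0$ has a unique bounded solution with datum $\rho_0$. It belongs to $\mathcal{C}([0,T];L^2_\loc)$, and $b(\rho)$ is a solution for every continuous function $b$.
\item[(b)] Let $\varrho$ and $1/\varrho$ be positive and bounded on $\R^2$, with $\varrho$ constant outside a ball. If $Q\in H^1(\R^2)$ solves $\dv(\varrho^{-1}\nabla Q)+\kappa Q=0$ with $\kappa>0$, then $Q=0$.
\item[(c)] {\rm(Wiener, see \cite{RS})} If a finite measure $m$ on $\R$ has no atom, then $\Lambda^{-1}\int_{-\Lambda}^\Lambda|\widehat m|^2\to0$ as $\Lambda\to\infty$.
\end{enumerate}
\end{proposition}

In (b), $Q$ vanishes outside the ball by Rellich's theorem \cite{Rel}. It then vanishes everywhere, because unique continuation holds for planar elliptic equations in divergence form with bounded measurable coefficients \cite{Aless}.

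\section{A reformulation of System \eqref{NS} and outline of the proof}\label{S3}

\subsection{Change of unknowns}

If $(\rho,P,u)$ solves \eqref{NS} on $\Omega$, then
\begin{equation}\label{scaling}
(t,x)\longmapsto(\rho,P,\eps u)(\eps^2t,\eps x)
\end{equation}
solves $(NS_1)$ on $\Omega_L$, with $L=1/\eps$ for the torus and $L=\infty$ for the plane. Until the end of Section \ref{S5} we therefore take $\eps=1$. We write $\Phi=\Phi(u)$ and
\[
q=P-1,\qquad \theta=\dv u,\qquad a=\dot u,\qquad V=P^{-1/\gamma},\qquad W=P^{-1-1/\gamma},\qquad y=\rho V .
\]
The pressure equation gives
\begin{equation}\label{Veq}
\dot V=V\theta-\beta,\qquad \beta=\frac{\gamma-1}{\gamma}W\Phi .
\end{equation}
Hence the system becomes
\begin{equation}\label{III}
\left\{
\begin{aligned}
&\dot y=-\frac{\gamma-1}{\gamma}\,\frac{\Phi}{P}\,y,\\
&\dot q+\gamma P\theta=(\gamma-1)\Phi,\\
&\rho a+\nabla q=\cA u,\qquad\qquad\rho=y/V .
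\end{aligned}
\right.
\end{equation}
The mode $y$ is transported up to a quadratic term. We now derive the equations for $\theta$, $a$ and $\nabla q$. None of them contains a derivative of $y$.

Let $M=(\partial_ju^i)_{ij}$, $J=\det M$ and $N=\theta I-M$. We have
\[
\dot M=\nabla a-M^2,\qquad M^2=\theta M-JI,\qquad NM=JI,\qquad \partial_jN_{jk}=0 .
\]
Since $\dot\theta=\tr\dot M$ and $\dot J=\tr(N\dot M)$, it follows that
\begin{equation}\label{kin}
\dot\theta+\theta^2=\dv a+2J,\qquad\qquad \dot J+\theta J=\dv(Na).
\end{equation}

For a matrix $B$, put $S[B]=\mu(B+B^T)+\lambda\tr B\,I$. The momentum equation reads $\rho a^i=\partial_j\sigma_{ij}$ with $\sigma=S[M]-qI$. Applying $f\mapsto\partial_tf+\dv(uf)$ to it yields
\[
\rho\dot a^i=\partial_j\big(\dot\sigma_{ij}+\sigma_{ik}N_{jk}\big).
\]
As $\dot\sigma=S(a)-S[M^2]+(\gamma P\theta-(\gamma-1)\Phi)I$, we obtain
\begin{equation}\label{aeq}
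\rho\dot a-\cA a-\gamma\nabla(P\theta)=\dv G-N^T\nabla q,
\end{equation}
where $G=S[M]N^T-S[M^2]-(\gamma-1)\Phi I$ satisfies $|G|\leq C|\nabla u|^2$.

Finally, the effective viscous flux $F=\nu\theta-q$ of \cite{Hoff} satisfies $\Delta F=\dv(\rho a)$. Differentiating the equation of $q$ gives
\begin{equation}\label{gradq}
(\partial_t+u\cdot\nabla)\nabla q+\frac{\gamma P}{\nu}\nabla q=-\frac{\gamma P}{\nu}\nabla F-\gamma\theta\nabla q-M^T\nabla q+(\gamma-1)\nabla\Phi .
\end{equation}

\subsection{Elements of proof for Theorem \ref{Th1}}

We shall work under the pointwise bounds
\begin{equation}\label{H}
\rho_*/2\leq\rho\leq2\rho^*,\qquad |q|\leq1/2 .
\end{equation}
For a time interval $I$, we set
\begin{gather*}
\cN(t)=\|a(t)\|_2+\|\theta(t)\|_2+\|\nabla q(t)\|_2+\|\nabla q(t)\|_4+\|\nabla u(t)\|_2^2,\\
X(I)=\sup_I\cN+\|\nabla a\|_{2,2}+\|\nabla q\|_{4,4}.
\end{gather*}
The next proposition is the central estimate of the paper. It involves neither the length of $I$ nor the size of the energy.

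\begin{proposition}\label{Main}
There are constants $\eta\in(0,1)$ and $K\geq2$ such that every smooth solution on $I=[t_0,t_1]$ which satisfies \eqref{H}, $\|\nabla u\|_{2,2}\leq\eta$ and $X(I)\leq\eta$ also satisfies
\[
X(I)\leq K\cN(t_0).
\]
\end{proposition}

It leads to the following result.

\begin{theorem}\label{Th3}
There are constants $C_0,C_1$ with the following property. Let $L\in[1,\infty]$, $\rho_*\leq\rho_0\leq\rho^*$, $q_0\in H^1\cap W^{1,4}$ and $u_0\in H^2$. Set $E=1+\|(q_0,u_0)\|_2^2$ and
\[
\delta=\|\nabla q_0\|_2+\|\dv u_0\|_2+\|\nabla q_0\|_4+\|\nabla u_0\|_2^2+\|\nabla^2u_0\|_2 .
\]
If $(\delta+L^{-1})e^{C_0E}\leq1$, then $(NS_1)$ has a unique global strong solution on $\Omega_L$. It satisfies \eqref{H} and, on $I=\R_+$,
\begin{gather}
\|(q,u)\|_{\infty,2}^2+\|\nabla u\|_{2,2}^2\leq C_1E,\qquad X(\R_+)\leq e^{C_1E}\delta,\label{A}\\
\|q\|_{\infty,\infty}+\|\nabla u\|_{2,\infty}\leq e^{C_1E}(\delta+L^{-1})^{1/3}.\label{B}
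\end{gather}
If the data are as in Proposition \ref{Local}, the solution is smooth for all time.
\end{theorem}

The change of variables \eqref{scaling} preserves $E$ and gives $\delta=\eps D$ and $L^{-1}\leq\eps$. It turns \eqref{A}--\eqref{B} into \eqref{est1}--\eqref{est3}. Thus Theorem \ref{Th3} implies Theorem \ref{Th1}.

\section{Analysis of the dissipative subsystem}\label{S4}

We prove Proposition \ref{Main}. Consider a smooth solution satisfying \eqref{H} on $I=[t_0,t_1]$, and write $X=X(I)$. We shall often use
\[
\frac{d}{dt}\int f=\int(\dot f+\theta f),\qquad\qquad\frac{d}{dt}\int\rho f=\int\rho\dot f .
\]
Elliptic regularity gives, for $r=2,4$,
\begin{equation}\label{ell}
\|\nabla F\|_r\leq C\|a\|_r,\qquad\|\nabla^2u\|_r\leq C(\|a\|_r+\|\nabla q\|_r).
\end{equation}
On the torus, $\int\rho a=0$ and $\int\nabla u=0$. Hence \eqref{GN} and \eqref{ell} yield, in both geometries,
\begin{gather}
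\|a\|_{4,4}\leq C\|a\|_{\infty,2}^{1/2}\|\nabla a\|_{2,2}^{1/2}\leq CX,\qquad\|\nabla^2u\|_{\infty,2}+\|\nabla^2u\|_{4,4}\leq CX,\label{p1}\\
\|\nabla u\|_{4,4}^2\leq C\|\nabla u\|_{2,2}X,\qquad\|\nabla u\|_{3,3}^3\leq C\|\nabla u\|_{2,2}^2X,\qquad\|\nabla u\|_{3,\infty}\leq C\|\nabla u\|_{2,2}^{1/3}X^{2/3}.\label{p2}
\end{gather}

\subsection{The weighted energy functional}

We define
\[
\cL=\frac12\int\big(W\rho|a|^2+\gamma V\theta^2\big)-2\gamma\int(V-1)J .
\]

\begin{lemma}\label{Lyap}
There is a constant $c>0$ such that
\[
\frac{d\cL}{dt}+c\|\nabla a\|_2^2\leq C\int\Big[\big(|\nabla u|+|\nabla u|^2\big)|a|\big(|a|+|\nabla q|\big)+|\nabla q||a||\nabla a|+|\nabla u|^2|\nabla a|+|\nabla u|^4\Big].
\]
\end{lemma}

\begin{proof}
We multiply \eqref{aeq} by $Wa$ and integrate. Since $WP=V$, we find
\begin{equation}\label{L1}
\frac12\frac{d}{dt}\int W\rho|a|^2+\int W\Phi(a)+\gamma\int V\theta\dv a=R_1,
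\end{equation}
where
\[
R_1=\frac12\int\dot W\rho|a|^2-\int\big(S(a)+G+\gamma P\theta I\big):(a\otimes\nabla W)-\int WG:\nabla a-\int Wa\cdot N^T\nabla q .
\]
By \eqref{kin},
\[
\int V\theta\dv a=\int V\theta(\dot\theta+\theta^2)-2\int V\theta J .
\]
Both terms are time derivatives up to admissible errors. Indeed, \eqref{Veq} and \eqref{kin} give
\begin{align*}
\frac{d}{dt}\int V\theta^2&=\int\big(\dot V\theta^2+2V\theta\dot\theta+V\theta^3\big)=2\int V\theta(\dot\theta+\theta^2)-\int\beta\theta^2,\\
\frac{d}{dt}\int(V-1)J&=\int\dot VJ+\int(V-1)\dv(Na)=\int V\theta J-\int\beta J-\int\nabla V\cdot Na .
\end{align*}
The first line is the reason for the choice of $W$: any other power of $P$ would leave a term in $\theta^3$. Inserting these identities in \eqref{L1}, we obtain
\[
\frac{d\cL}{dt}+\int W\Phi(a)=R_1+\gamma\int\Big(2\beta J-\frac12\beta\theta^2+2\nabla V\cdot Na\Big).
\]
As $\Phi(a)\geq0$, we have $\int W\Phi(a)\geq c\|\nabla a\|_2^2$. To conclude, we use the bounds
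\[
|\nabla V|+|\nabla W|\leq C|\nabla q|,\qquad|\dot W|\leq C(|\nabla u|+|\nabla u|^2),\qquad|G|+\beta+|J|\leq C|\nabla u|^2.\qedhere
\]
\end{proof}

\subsection{The damping effect for the pressure gradient}

We test \eqref{gradq} with $|\nabla q|^{r-2}\nabla q$ for $r=2,4$, and we use \eqref{ell} and $P\geq1/2$. This gives
\[
\|\nabla q(t)\|_r\leq e^{-c(t-t_0)}\|\nabla q(t_0)\|_r+C\int_{t_0}^te^{-c(t-s)}\Big(\|a\|_r+\|\nabla u\|_\infty\big(\|a\|_r+\|\nabla q\|_r\big)\Big)ds .
\]
The product in the integrand is bounded by $C\|\nabla u\|_{3,\infty}X$, in $L^3(I)$ if $r=2$ and in $L^{12/7}(I)$ if $r=4$. Young's convolution inequality therefore yields
\begin{align}
\|\nabla q\|_{\infty,2}+\|\nabla q\|_{\infty,4}+\|\nabla q\|_{4,4}&\leq C\big(\cN(t_0)+\|a\|_{\infty,2}+\|a\|_{4,4}+\|\nabla u\|_{3,\infty}X\big),\label{q1}\\
\|\nabla q\|_{2,4}&\leq C\big(\cN(t_0)+\|a\|_{2,4}+\|\nabla u\|_{3,\infty}X\big).\label{q2}
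\end{align}

\subsection{Closing the estimate}

We now assume that $\|\nabla u\|_{2,2}\leq\eta$ and $X\leq\eta\leq1$. The equation of $M$ gives
\[
\frac{d}{dt}\|\nabla u\|_2^2\leq C\|\nabla u\|_2\|\nabla a\|_2+C\|\nabla u\|_3^3 .
\]
Hence, by \eqref{p2},
\begin{equation}\label{c1}
\|\nabla u\|_{\infty,2}^2\leq\cN(t_0)+C\eta X .
\end{equation}
By H\"older's inequality, \eqref{p1} and \eqref{p2}, the time integral of the right-hand side in Lemma \ref{Lyap} is at most
\[
C\Big[\big(\|\nabla u\|_{2,2}+\|\nabla u\|_{4,4}^2\big)X^2+X^3+\|\nabla u\|_{4,4}^2X+\|\nabla u\|_{4,4}^4\Big]\leq C\eta X^2 .
\]
By \eqref{Wente} and \eqref{c1}, at every time of $I$,
\[
\Big|\int(V-1)J\Big|\leq C\|\nabla q\|_2\|\nabla u\|_2^2\leq CX\big(\cN(t_0)+\eta X\big).
\]
We integrate Lemma \ref{Lyap} in time. Since $\cN(t_0)\leq X$, we find
\begin{equation}\label{c2}
\|a\|_{\infty,2}^2+\|\theta\|_{\infty,2}^2+\|\nabla a\|_{2,2}^2\leq C\cN(t_0)X+C\eta X^2 .
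\end{equation}
In \eqref{q1} we have $\|\nabla u\|_{3,\infty}\leq C\eta$ and $\|a\|_{4,4}\leq C(\|a\|_{\infty,2}+\|\nabla a\|_{2,2})$. Adding the squares of \eqref{q1} and \eqref{c1} to a large multiple of \eqref{c2}, we arrive at
\[
X^2\leq C\cN(t_0)X+C\eta X^2 .
\]
Choosing $\eta$ small proves Proposition \ref{Main}.\qed

\section{Proof of Theorem \ref{Th3}}\label{S5}

\subsection*{First step: uniform estimates}

Consider a smooth solution whose data satisfy the assumptions of Theorem \ref{Th3}. Applying \eqref{GN} to $q$ minus its mean, we have
\begin{equation}\label{qinf}
\|q\|_\infty\leq C\|q\|_2^{1/3}\|\nabla q\|_4^{2/3}+L^{-1}\|q\|_2 .
\end{equation}
The momentum equation gives $\cN(0)\leq C\delta$. So if $C_0$ is large, the bounds \eqref{H} and $X([0,T])\leq\eta$ hold for small $T$. We assume that they hold on $I=[0,T]$, write $X=X(I)$, and improve them.

\smallskip\noindent\emph{Energy.} The function $H(P)=(P-\gamma P^{1/\gamma}+\gamma-1)/(\gamma-1)$ is comparable to $q^2$ for $|q|\leq1/2$. It satisfies
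\[
\partial_tH+\dv(Hu)=-q\theta+(1-P^{1/\gamma-1})\Phi .
\]
Adding the balance of kinetic energy, we get
\[
\frac{d}{dt}\int\Big(\frac12\rho|u|^2+H(P)\Big)+\int P^{1/\gamma-1}\Phi=0 .
\]
Therefore
\begin{equation}\label{energy}
\|(q,u)\|_{\infty,2}^2+\|\nabla u\|_{2,2}^2\leq CE .
\end{equation}

\smallskip\noindent\emph{Derivatives.} By \eqref{energy}, we can split $I$ into $n\leq1+CE\eta^{-2}$ consecutive intervals, on each of which $\|\nabla u\|_{2,2}\leq\eta$. Applying Proposition \ref{Main} to them in turn, we obtain
\begin{equation}\label{Xb}
X\leq(K+K^2+\dots+K^n)\,\cN(0)\leq e^{CE}\delta .
\end{equation}

\smallskip\noindent\emph{The undamped mode.} To control $y$ we need $\nabla u$ in $L^2(I;L^\infty)$. We test the momentum equation with $a$ and use \eqref{kin}:
\[
\int\rho|a|^2=-\int S(u):\nabla a+\frac{d}{dt}\int q\theta-\int\dot q\,\theta-2\int qJ .
\]
The last two integrals are bounded by $C\|\nabla u\|_2^2+C\|\nabla u\|_3^3$. By \eqref{energy}, \eqref{p2} and $X\leq1$,
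\[
\|a\|_{2,2}^2\leq C\big(E^{1/2}X+E+EX\big)\leq CE .
\]
Thus $\|a\|_{2,4}\leq C\|a\|_{2,2}^{1/2}\|\nabla a\|_{2,2}^{1/2}\leq CE^{1/4}X^{1/2}$. By \eqref{q2}, \eqref{p2} and \eqref{ell}, the same bound holds for $\|\nabla q\|_{2,4}$ and $\|\nabla^2u\|_{2,4}$. Consequently
\[
\|\nabla u\|_{2,\infty}\leq C\|\nabla u\|_{2,2}^{1/3}\|\nabla^2u\|_{2,4}^{2/3}\leq C(EX)^{1/3}.
\]
Together with \eqref{qinf}, \eqref{energy} and \eqref{Xb}, this proves \eqref{A} and \eqref{B} on $I$, with $C_1$ independent of $C_0$. Since $\rho=yP^{1/\gamma}$, the first equation of \eqref{III} shows that along each trajectory
\[
|\log\rho-\log\rho_0|\leq C\big(\|q\|_{\infty,\infty}+\|\nabla u\|_{2,\infty}^2\big).
\]
If $C_0$ is large enough, we conclude that
\[
X\leq\eta/2,\qquad |q|\leq1/4,\qquad 2\rho_*/3\leq\rho\leq3\rho^*/2 .
\]
By continuity, \eqref{H}, \eqref{A} and \eqref{B} hold as long as the smooth solution exists.

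\subsection*{Second step: smooth solutions are global}

Suppose that the lifespan $T^*$ is finite. In this step, constants may depend on the data and on $T^*$. We know that $u\in L^\infty(H^2)$, $\nabla u\in L^2(L^\infty)$ and $\nabla^2u\in L^4(L^4)$ on $[0,T^*)$. The mass equation gives
\[
\frac{d}{dt}\|\nabla\rho\|_4\leq C\|\nabla u\|_\infty\|\nabla\rho\|_4+C\|\nabla^2u\|_4 ,
\]
so $\|\nabla\rho\|_4$ is bounded. Let $b=1/\rho-1/\bar\rho$, which solves $\dot b=(b+1/\bar\rho)\theta$, and let
\[
Y=1+\|(b,q)\|_{H^4}^2+\sum_{|\alpha|=3}\int\Phi(\partial^\alpha u).
\]
This quantity controls $\|u\|_{H^4}^2$. We use Moser's inequality
\[
\|\partial^\alpha f\,\partial^{\alpha'}g\|_2\leq C\big(\|f\|_\infty\|g\|_{H^4}+\|g\|_\infty\|f\|_{H^4}\big),\qquad|\alpha|+|\alpha'|\leq4 .
\]
Applied to the pairs $(\nabla u,b)$, $(\nabla u,q)$ and $(\nabla u,\nabla u)$, it gives
\[
\frac{d}{dt}\|(b,q)\|_{H^4}^2\leq C(1+\|\nabla u\|_\infty)\big(Y+Y^{1/2}\|\nabla^5u\|_2\big).
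\]
Next, for $|\alpha|=3$, we apply $\partial^\alpha$ to $\partial_tu=\rho^{-1}(\cA u-\nabla q)-u\cdot\nabla u$ and test with $-\cA\partial^\alpha u$. The terms $\partial^\alpha(\rho^{-1}\nabla q)$ and $\partial^\alpha(u\cdot\nabla u)$ are bounded in $L^2$ by $CY^{1/2}$. By interpolation,
\[
\|[\partial^\alpha,b]\cA u\|_2\leq C\|\nabla b\|_4\|\nabla^4u\|_4+C\|\nabla^3b\|_4\|\nabla^2u\|_4\leq CY^{1/4}\|\nabla^5u\|_2^{1/2}+CY^{1/2}\|\nabla^2u\|_4 .
\]
The term $\int\rho^{-1}|\cA\partial^\alpha u|^2$ absorbs all occurrences of $\|\nabla^5u\|_2$, and we get
\[
Y'\leq C\big(1+\|\nabla u\|_\infty^2+\|\nabla^2u\|_4^2\big)Y .
\]
So $Y$ is bounded on $[0,T^*)$, which contradicts Proposition \ref{Local}.

\subsection*{Third step: existence for rough data}

We mollify the data. In the plane, we first replace $\rho_0$ by $\rho_*$ outside the ball of radius $n$. This preserves the bounds on $\rho_0$ and increases neither $E$ nor $\delta$. We obtain global smooth solutions $(\rho^n,q^n,u^n)$ satisfying \eqref{H}, \eqref{A} and \eqref{B}.

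Then $u^n$ is bounded in $L^\infty(H^2)$ and $q^n$ in $L^\infty(H^1\cap W^{1,4})$. By the equations, $(\partial_tu^n,\partial_tq^n)$ is bounded in $L^\infty(L^2)$. Along a subsequence, $u^n$ converges in $\mathcal{C}([0,T];H^1_\loc)$, $q^n$ converges locally uniformly, and $\rho^n$ converges weakly-$*$ in $L^\infty$. This is enough to pass to the limit, once the momentum equation is written in conservative form. The limit is a strong solution, and the estimates persist by lower semicontinuity.

\subsection*{Fourth step: uniqueness}

We use Lagrangian coordinates, as in \cite{PZZ}. Consider two strong solutions with the same data and with flows $\psi_1,\psi_2$. Set
\[
\Xi_i=\nabla\psi_i,\qquad U_i=u_i\circ\psi_i,\qquad Q_i=q_i\circ\psi_i,\qquad M_i=\nabla U_i\,\Xi_i^{-1}.
\]
Then $(\rho_i\circ\psi_i)\det\Xi_i=\rho_0$, $\partial_t\Xi_i=\nabla U_i$, and
\[
\rho_0\partial_tU_i=\dv\big((S[M_i]-Q_iI)\cof\Xi_i\big),\qquad\partial_tQ_i=-\gamma(1+Q_i)\tr M_i+(\gamma-1)S[M_i]:M_i .
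\]
We work on $I=(0,\tau)$ with $\tau$ small, denote differences by $[\![\cdot]\!]$, and let constants depend on the two solutions. Put $Z=\|\nabla[\![U]\!]\|_{2,2}$ and $m(t)=1+\|\nabla U_1\|_\infty+\|\nabla U_2\|_\infty$, so that $m\in L^2$. We have
\[
|\Xi_i-I|\leq C\tau^{1/2},\qquad\|[\![\Xi]\!]\|_{\infty,2}\leq\tau^{1/2}Z,\qquad|\partial_t[\![Q]\!]|\leq Cm|\nabla[\![U]\!]|+Cm^2\big(|[\![Q]\!]|+|[\![\Xi]\!]|\big).
\]
Gronwall's lemma gives $\|[\![Q]\!]\|_{\infty,2}\leq CZ$. Moreover $\rho_0\partial_t[\![U]\!]-\cA[\![U]\!]=\dv R$, with
\[
|R|\leq C\big(\tau^{1/2}|\nabla[\![U]\!]|+m|[\![\Xi]\!]|+|[\![Q]\!]|\big),\qquad\text{hence}\qquad\|R\|_{2,2}\leq C\tau^{1/2}Z .
\]
Testing with $[\![U]\!]$ yields $\mu Z^2\leq C\tau^{1/2}Z^2$. So the solutions agree on a short interval. The set of times up to which they agree is closed, and the same argument shows that it is open. This completes the proof of Theorem \ref{Th3}.\qed

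\section{Incompressible limit}\label{S6}

We return to the original variables and prove Theorem \ref{Th2}. By Theorem \ref{Th1}, $\rho^\eps$ is bounded from above and from below, and $p^\eps$ is bounded in $L^\infty(H^1)$. The velocity $u^\eps$ is bounded in $L^\infty(L^2)$ and $\nabla u^\eps$ in $L^2(L^2)$, so $u^\eps$ is bounded in $L^4(L^4)$. The left-hand side of \eqref{est3} tends to zero. We write the last two equations of \eqref{NS} as
\begin{equation}\label{acou}
\left\{
\begin{aligned}
&\eps\partial_t(\rho^\eps u^\eps)+\nabla p^\eps=\eps\dv B^\eps,&&B^\eps=S(u^\eps)-\rho^\eps u^\eps\otimes u^\eps,\\
&\eps\partial_tp^\eps+\gamma\dv u^\eps=\eps(f_1^\eps+f_2^\eps),
\end{aligned}
\right.
\end{equation}
with $f_1^\eps=-u^\eps\cdot\nabla p^\eps-\gamma p^\eps\dv u^\eps$ and $f_2^\eps=(\gamma-1)\eps\Phi(u^\eps)$. On bounded time intervals,
\begin{equation}\label{src}
B^\eps\text{ is bounded in }L^2(L^2),\qquad f_1^\eps\text{ is bounded in }L^2(L^{4/3}),\qquad f_2^\eps\to0\text{ in }L^1(L^2).
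\end{equation}
We extract a subsequence such that $u^\eps\rightharpoonup v$, $\rho^\eps\rightharpoonup\rho$ and $\frac12|u^\eps-v|^2\rightharpoonup k$. Then $\dv v=0$. Also $\nabla|u^\eps|^2\rightharpoonup\nabla(|v|^2+2k)$ in $L^{4/3}(L^{4/3})$, so that $\nabla k$ belongs to this space.

\subsection{Recovering a solution of System \eqref{INS}}

\noindent\emph{The density.} The mass equation shows that $\rho^\eps\to\rho$ in $\mathcal{C}([0,T];H^{-1}_\loc)$. Hence $\rho^\eps u^\eps\rightharpoonup\rho v$, and $\rho$ solves the first equation of \eqref{INS}. The undamped mode $y^\eps=\rho^\eps(P^\eps)^{-1/\gamma}$ satisfies
\[
\partial_t(\rho^\eps y^\eps)+\dv(\rho^\eps y^\eps u^\eps)=\rho^\eps\dot y^\eps,\qquad |\dot y^\eps|\leq C\eps^2|\nabla u^\eps|^2\to0\ \text{ in }L^1(L^\infty).
\]
So $\rho^\eps y^\eps$ converges in the same sense to a solution of the same equation, with datum $\rho_0^2$. By Proposition \ref{Tools}(a), this solution is $\rho^2$. Since $\rho^\eps y^\eps-(\rho^\eps)^2\to0$ uniformly, both $\rho^\eps(t_\eps)\rightharpoonup\rho(t)$ and $\rho^\eps(t_\eps)^2\rightharpoonup\rho(t)^2$ whenever $t_\eps\to t$. Therefore $\rho^\eps\to\rho$ in $\mathcal{C}([0,T];L^r_\loc)$ for all $r<\infty$.

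\smallskip\noindent\emph{The momentum.} If $g\in\mathcal{C}_c^\infty$ is divergence free, then $\frac{d}{dt}\int\rho^\eps u^\eps\cdot g$ is bounded in $L^2(0,T)$. By density,
\begin{equation}\label{sol}
\int\rho^\eps u^\eps\cdot g\to\int\rho v\cdot g\quad\text{in }L^\infty(0,T),\qquad\text{for all }g\in L^2\text{ with }\dv g=0 .
\end{equation}
Next, $\rho^\eps$ converges in $L^4_\loc$, while $u^\eps$ is bounded in $L^4(L^4)\cap L^2(H^1)$. Hence
\begin{equation}\label{equi}
\rho^\eps u^\eps\text{ and }\rho^\eps v\text{ are equicontinuous in }L^2_\loc([0,T]\times\Omega)\text{ with respect to translations in }x .
\end{equation}
By \eqref{sol}, every spatial mollification of $\curl(\rho^\eps u^\eps)$ converges in $L^2_\loc$. Combining this with \eqref{equi}, we get
\begin{equation}\label{curl}
\curl(\rho^\eps u^\eps)\to\curl(\rho v)\quad\text{strongly in }L^2(0,T;H^{-1}_\loc).
\end{equation}

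\smallskip\noindent\emph{The convective term.} Let $\varphi\in\mathcal{C}_c^\infty([0,\infty)\times\Omega)$ be divergence free. With $u\wedge\varphi=u^1\varphi^2-u^2\varphi^1$ and $\nabla^\perp=(-\partial_2,\partial_1)$, we have $\nabla^\perp(u\wedge\varphi)=\varphi\dv u+u\cdot\nabla\varphi-\varphi\cdot\nabla u$. Thus
\begin{equation}\label{conv}
\rho^\eps u^\eps\otimes u^\eps:\nabla\varphi=\rho^\eps u^\eps\cdot\nabla^\perp(u^\eps\wedge\varphi)+\tfrac12\rho^\eps\varphi\cdot\nabla|u^\eps|^2-\rho^\eps u^\eps\cdot\varphi\,\dv u^\eps .
\end{equation}
We integrate in space and time. The first term on the right passes to the limit by \eqref{curl}. The second one tends to $\iint\rho\varphi\cdot\nabla(\frac12|v|^2+k)$. For the third one, \eqref{acou} and an integration by parts in time give
\begin{align*}
\gamma\iint\rho^\eps u^\eps\cdot\varphi\dv u^\eps={}&-\iint p^\eps\varphi\cdot\nabla p^\eps-\eps\iint B^\eps:\nabla(p^\eps\varphi)+\eps\int p_0^\eps\rho_0u_0^\eps\cdot\varphi(0)\\
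&+\eps\iint\rho^\eps u^\eps\cdot\big(p^\eps\partial_t\varphi+(f_1^\eps+f_2^\eps)\varphi\big).
\end{align*}
The first integral vanishes because $\dv\varphi=0$. The others tend to zero by \eqref{src} and the bound on $p^\eps$ in $L^\infty(H^1)$. Comparing with \eqref{conv} written for $(\rho,v)$, we conclude that
\[
\iint\rho^\eps u^\eps\otimes u^\eps:\nabla\varphi\longrightarrow\iint\big(\rho v\otimes v:\nabla\varphi+\rho\nabla k\cdot\varphi\big).
\]
The remaining terms of the momentum equation pass to the limit by weak convergence. So $(\rho,v,k)$ solves \eqref{INS}.

\subsection{Localization of the limit density}

\begin{lemma}\label{Linf}
Let $\Omega=\R^2$. Then $v\in L^1(0,T;L^\infty)$ for every $T$. If $\rho_0$ is constant outside a compact set, so is $\rho(t)$ for every $t$.
\end{lemma}

\begin{proof}
Constants may depend on $T$ and on the solution. For almost every $s\in(0,T)$, we have $v(s)\in H^1$. Let $z$ be the solution of \eqref{lin} on $(s,T+1)$ with $z(s)=v(s)$, given by Proposition \ref{Stokes}. For $t\in(s,T+1)$ and a divergence-free $g\in H^1$, let $\varphi$ solve the backward problem \eqref{back} on $(s,t)$ with $\varphi(t)=g$.

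By density, $\varphi$ is an admissible test function in \eqref{INS}. Testing \eqref{back} with $v$, we get $\frac{d}{d\tau}\int\rho v\cdot\varphi=\int\rho\nabla k\cdot\varphi$. The equations \eqref{lin} and \eqref{back} give $\frac{d}{d\tau}\int\rho z\cdot\varphi=0$. Hence, for almost every $t$,
\[
\int\rho(t)(v-z)(t)\cdot g=\int_s^t\!\!\int\rho\nabla k\cdot\varphi\leq C\|\nabla k\|_{L^{4/3}((s,t)\times\R^2)}\|g\|_2 .
\]
Taking $g=(v-z)(t)$, we obtain
\[
\|(v-z)(t)\|_2\leq C\|\nabla k\|_{L^{4/3}((s,t)\times\R^2)}.
\]

Let $\Delta_j$, $j\geq0$, be the Littlewood--Paley blocks at frequency $2^j$. Bernstein's inequalities give $\|\Delta_jf\|_\infty\leq C2^j\|f\|_2$ and $\|\Delta_jf\|_\infty\leq C2^{-j}\|\nabla^2f\|_2$. We apply the first one to $v-z$ and the second one to $z$. For $0<h\leq1$, this yields
\[
\int_s^{s+h}\|\Delta_jv\|_\infty\,dt\leq C2^jh\,\|\nabla k\|_{L^{4/3}((s,s+h)\times\R^2)}+C2^{-j}h^{1/2}\|\nabla v(s)\|_2 .
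\]
We integrate over $s\in(0,T)$. By H\"older's inequality and Fubini's theorem, the norm of $\nabla k$ contributes at most $Ch^{3/4}$. We then divide by $h$ and add the bound $\int_0^h\|\Delta_jv\|_\infty\leq C2^jh$. We find
\[
\int_0^T\|\Delta_jv\|_\infty\,dt\leq C2^jh^{3/4}+C2^{-j}h^{-1/2}.
\]
For $h=2^{-8j/5}$ the right-hand side is $C2^{-j/5}$, which is summable. The low frequencies are controlled by $\|v\|_2$. This proves the first claim.

Suppose that $\rho_0=\bar\rho$ for $|x|\geq R$, and let $\ell(t)=\int_0^t\|v\|_\infty$. By Proposition \ref{Tools}(a), $|\rho-\bar\rho|$ solves the continuity equation. Hence, for any $x_0$ and any smooth, nonnegative, nonincreasing function $\chi$ vanishing for large arguments, the quantity
\[
\int|\rho(t,x)-\bar\rho|\,\chi\big(|x-x_0|+\ell(t)\big)\,dx
\]
is nonincreasing. It follows that $\rho(t)=\bar\rho$ for $|x|\geq R+\ell(t)$.
\end{proof}

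\subsection{Disappearance of the acoustic waves}

Assume (i) or (ii). Fix $t_0\geq0$ and put $\varrho=\rho(t_0)$. Let $\mathcal{H}$ be the space of pairs $Z=(U,Q)\in L^2$, with scalar product $\langle Z,Z'\rangle=\int(\varrho U\cdot U'+\gamma^{-1}QQ')$. The frozen acoustic operator
\[
\mathbb{L}Z=-\big(\varrho^{-1}\nabla Q,\ \gamma\dv U\big),\qquad\text{with domain }\{\dv U\in L^2,\ Q\in H^1\},
\]
is skew-adjoint, and $\mathcal{C}_c^\infty$ is a core for it.

Given a field $g\in\mathcal{C}_c^\infty$, we write $g=g_0+g_1$, where $g_0$ is divergence free and $g_1$ is orthogonal in $L^2(\varrho\,dx)$ to all divergence-free fields. Then $\Gamma=(g_1,0)$ is orthogonal to $\ker\mathbb{L}$. We set $h^\eps(t)=\int\rho^\eps u^\eps\cdot g_1$, which is uniformly bounded.

\begin{lemma}\label{RAGE}
We have
\[
\lim_{\Lambda\to\infty}\ \limsup_{\eps\to0,\ t\to t_0}\ \frac1\Lambda\int_0^\Lambda|h^\eps(t+\eps\tau)|^2d\tau=0 .
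\]
\end{lemma}

\begin{proof}
Let $\eps_n\to0$ and $t_n\to t_0$, and set $Z^n(\tau)=(u^{\eps_n},p^{\eps_n})(t_n+\eps_n\tau)$. This family is bounded in $\mathcal{H}$, and $\rho^{\eps_n}(t_n+\eps_n\tau)\to\varrho$ in $L^2_\loc$. In the variable $\tau$, the operator $\eps\partial_t$ becomes $\partial_\tau$. By \eqref{src}, the right-hand sides of \eqref{acou}, tested against a function in $\mathcal{C}_c^\infty$, tend to zero in $L^1(0,\Lambda;d\tau)$.

By the Arzel\`a--Ascoli theorem, a subsequence of $Z^n(\tau)$ converges weakly in $\mathcal{H}$, for every $\tau$, to a bounded weak solution of $\partial_\tau Z=\mathbb{L}Z$. Since $\mathcal{C}_c^\infty$ is a core, this solution is $Z(\tau)=e^{\tau\mathbb{L}}Z(0)$. Moreover $\|Z(0)\|_{\mathcal{H}}\leq C$ independently of the sequence, and
\[
h^{\eps_n}(t_n+\eps_n\tau)\to\langle e^{\tau\mathbb{L}}Z(0),\Gamma\rangle .
\]

In case (i), the quantity $D$ of Theorem \ref{Th1} tends to zero. By \eqref{est2}, $Z(\tau)\in\ker\mathbb{L}$, so the last limit vanishes.

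In case (ii), $\mathbb{L}$ has no nonzero eigenvalue. Indeed, $\mathbb{L}Z=i\omega Z$ implies $\gamma\dv(\varrho^{-1}\nabla Q)+\omega^2Q=0$. For $\omega\neq0$, Lemma \ref{Linf} and Proposition \ref{Tools}(b) give $Q=0$, and then $U=0$. The spectral measure of $\Gamma$ therefore has no atom.

Let $\mathcal{T}$ map $Z(0)\in\mathcal{H}$ to the function $\tau\mapsto\langle e^{\tau\mathbb{L}}Z(0),\Gamma\rangle$ in $L^2(0,\Lambda;d\tau/\Lambda)$. Bounding $\mathcal{T}\mathcal{T}^*$ by its Hilbert--Schmidt norm, we get
\[
\|\mathcal{T}\|^4\leq\frac1{\Lambda^2}\int_0^\Lambda\!\!\int_0^\Lambda|\langle e^{(\tau-\tau')\mathbb{L}}\Gamma,\Gamma\rangle|^2d\tau\,d\tau'\leq\frac1\Lambda\int_{-\Lambda}^\Lambda|\langle e^{\tau\mathbb{L}}\Gamma,\Gamma\rangle|^2d\tau .
\]
This tends to zero as $\Lambda\to\infty$ by Proposition \ref{Tools}(c).
\end{proof}

\medskip\noindent\textbf{Completion of the proof of Theorem \ref{Th2}.}
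Let $m\geq0$ be a weak-$*$ limit point in $L^\infty(\R_+)$ of $|\int\rho^\eps(u^\eps-v)\cdot g|^2$. It does not depend on $t_0$. Let $h=\int\rho v\cdot g_1$, which is the weak limit of $h^\eps$. By \eqref{sol},
\[
\int\rho^\eps(u^\eps-v)\cdot g=h^\eps-h+o(1)\qquad\text{in }L^2_\loc(\R_+).
\]
So, for every nonnegative $\chi\in\mathcal{C}_c^\infty(0,\infty)$ and every $\Lambda$,
\[
\int\chi m\leq\limsup_{\eps\to0}\int\chi|h^\eps|^2=\limsup_{\eps\to0}\int\chi(t)\,\frac1\Lambda\int_0^\Lambda|h^\eps(t+\eps\tau)|^2d\tau\,dt .
\]
By Lemma \ref{RAGE}, the essential supremum of $m$ on a neighborhood of $t_0$ tends to zero as the neighborhood shrinks. As $t_0$ is arbitrary, $m=0$.

Thus $\int\rho^\eps(u^\eps-v)\cdot g\to0$ in $L^2(0,T)$ for every $g\in\mathcal{C}_c^\infty$. Every spatial mollification of $\rho^\eps(u^\eps-v)$ therefore tends to zero in $L^2_\loc$. By \eqref{equi}, so does $\rho^\eps(u^\eps-v)$ itself. Since $\rho^\eps\geq\rho_*/2$, we conclude that $u^\eps\to v$ in $L^2_\loc$ and that $k=0$.\qed

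\appendix
\section{A basic linear problem}

Let $I=(s,t)$ be bounded and let $v\in L^4(I\times\R^2)$ be divergence free. Let $\rho$ be bounded from above and from below and satisfy $\partial_t\rho+\dv(\rho v)=0$. We consider
\begin{alignat}{2}
\rho(\partial_\tau z+v\cdot\nabla z)-\mu\Delta z+\nabla\Pi&=0,&\qquad\dv z&=0,\label{lin}\\
-\rho(\partial_\tau\varphi+v\cdot\nabla\varphi)-\mu\Delta\varphi+\nabla\Pi'&=0,&\qquad\dv\varphi&=0.\label{back}
\end{alignat}

\begin{proposition}\label{Stokes}
For every divergence-free $g\in H^1(\R^2)$, System \eqref{lin} with $z(s)=g$ has a unique solution in $H^1(I;L^2)\cap L^2(I;H^2)$, and
\[
\|\nabla^2z\|_{2,2}\leq C\|\nabla g\|_2,\qquad\|z\|_{4,4}\leq C\|g\|_2 .
\]
The constant depends only on $\mu$, the bounds on $\rho$ and $\|v\|_{4,4}$. The same holds for \eqref{back} with $\varphi(t)=g$.
\end{proposition}

\begin{proof}
Let $\mathbb{P}$ be the Leray projector. For $\sigma\in[0,1]$ and a divergence-free $f\in L^2(I;L^2)$, consider the equation
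\[
\mathbb{P}\big[(1-\sigma+\sigma\rho)\partial_\tau z+\sigma\rho\,v\cdot\nabla z\big]-\mu\Delta z=f
\]
for a divergence-free field $z$. We test it with $\partial_\tau z$ and then read $\Delta z$ from the equation. Using \eqref{GN}, we get, uniformly in $\sigma$,
\begin{align*}
\frac{d}{d\tau}\|\nabla z\|_2^2+c\big(\|\partial_\tau z\|_2^2+\|\nabla^2z\|_2^2\big)&\leq C\|f\|_2^2+C\|v\|_4^2\|\nabla z\|_4^2\\
&\leq C\|f\|_2^2+\frac c2\|\nabla^2z\|_2^2+C\|v\|_4^4\|\nabla z\|_2^2 .
\end{align*}
Gronwall's lemma gives an a priori bound in the stated space, and in particular the first inequality. For $\sigma=0$ the problem is the heat equation, so the method of continuity gives existence and uniqueness for $\sigma=1$.

For $\sigma=1$ and $f=0$, the equation of $\rho$ implies
\[
\frac12\frac{d}{d\tau}\int\rho|z|^2+\mu\|\nabla z\|_2^2=0 .
\]
The second inequality follows from this identity and \eqref{GN}. System \eqref{back} reduces to \eqref{lin} by reversing time and replacing $v$ with $-v$.
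\end{proof}

\end{document}
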